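\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Mm}{\mathcal M}
\newcommand{\J}{\mathsf J}
\newcommand{\Ho}{\mathrm H}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

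\title{Closed characteristics in the absence of fast orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of a smooth star-shaped domain in $\R^{2n}$ carries at least $n$ geometrically distinct closed characteristics, provided that none has action below the symplectic homology capacity of the domain. Nothing is assumed about indices, degeneracy, pinching or symmetry. The result applies to every smooth convex hypersurface, including those which are not dynamically convex because their curvature degenerates.

The main ingredient holds for all star-shaped hypersurfaces. A closed orbit whose iterates carry local homology of asymptotically maximal degree is either irrationally elliptic or forces the existence of infinitely many closed orbits.
\end{abstract}

\maketitle

\section{Introduction}

Call a compact domain $W\subset\R^{2n}$ \textbf{star-shaped} if its boundary is smooth and transverse to the radial vector field. The closed characteristics on $\partial W$ are the closed Reeb orbits of the standard Liouville form, and the action of such an orbit is its period. An irrational ellipsoid has exactly $n$ simple closed orbits, and this is expected to be the minimum.

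\begin{Conjecture}\label{conj}
The boundary of every star-shaped domain in $\R^{2n}$ carries at least $n$ geometrically distinct closed characteristics.
\end{Conjecture}

The convex case is Conjecture 1.2 of \cite{ke}, and the general case is proposed in a footnote there. The conjecture is known for $n=2$ \cite{ch,ghhm}, so we assume throughout that $n\geq3$, and we set $m=n-1$. In these dimensions even the existence of a second orbit is open in general.

For possibly degenerate flows without symmetry, two kinds of hypotheses have led to the bound $n$. The first is pinching. Ekeland and Lasry \cite{el} treated convex hypersurfaces lying between spheres of radii $r$ and $R<\sqrt2\,r$. Kerman \cite{ke} recovered their theorem using Floer theory and isolated the role of convexity in it. Pinching alone produces $n$ closed orbits, and convexity only excludes \emph{fast} orbits, whose iterates might account for several of them.

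The second kind of hypothesis concerns the Conley--Zehnder index. Write $\hat\mu$ for the mean index, and $\mu_-\le\mu_+$ for the semicontinuous extensions of the Conley--Zehnder index $\mu$. The strongest result is due to \c Cineli, Ginzburg and G\"urel.

\begin{Theorem}[\cite{cgg1}]\label{cgg}
Conjecture \ref{conj} holds if $\partial W$ is dynamically convex, that is, if $\mu_-\geq n+1$ for every closed orbit.
\end{Theorem}

Here we show that excluding fast orbits is enough on its own, with no pinching and no condition on indices.

\subsection{Fast orbits}
Let $\SH^t(W)$ be the filtered symplectic homology of $W$ with coefficients in $\F_2$. For small $t>0$ it is one-dimensional. The \textbf{capacity} $c(W)$ is the infimum of those $t$ for which this initial class vanishes in $\SH^t(W)$. It is the period of a closed orbit. If $W$ lies between balls of radii $r$ and $R$, then $\pi r^2\le c(W)\le\pi R^2$.

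\begin{Definition}
A closed Reeb orbit on $\partial W$ is \textbf{fast} if its period is less than $c(W)$.
\end{Definition}

\begin{Theorem}\label{main}
Let $W\subset\R^{2n}$ be a star-shaped domain with no fast orbits. Then $\partial W$ carries at least $n$ geometrically distinct closed characteristics. If it carries only finitely many, then one of them is irrationally elliptic.
\end{Theorem}

Here \emph{irrationally elliptic} means that the linearized return map is diagonalizable and that its eigenvalues, the Floquet multipliers, lie on the unit circle and are not roots of unity. Unlike convexity, the hypothesis of Theorem \ref{main} is invariant under symplectomorphisms.

\subsection{Convex hypersurfaces}
By a theorem of Abbondandolo--Kang \cite{ak} and Irie \cite{ir}, the capacity of a convex body with smooth boundary is the smallest action of a closed characteristic. So we obtain the convex conjecture of \cite{ke} for all smooth hypersurfaces.

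\begin{Corollary}\label{convex}
The boundary of every convex body in $\R^{2n}$ with smooth boundary carries at least $n$ geometrically distinct closed characteristics.
\end{Corollary}

Theorem \ref{cgg} gives this when the second fundamental form is positive definite. Without that assumption, convexity does not imply dynamical convexity.

\begin{Example}
The domain $\{|z_0|^2+|z'|^4\le1\}\subset\C\times\C^{m}$ is strictly convex and has real analytic boundary. The orbit in the $z_0$-axis has $\mu_-=3-n$.
\end{Example}

\begin{Remark}
We do not prove Conjecture \ref{conj} in full. Fast orbits can be created by $C^0$-small changes of the contact form \cite{ke}, and our count of orbits breaks down in their presence. Nor do we claim that Theorem \ref{main} contains Theorem \ref{cgg} for nonconvex domains.
\end{Remark}

\subsection{Extremal orbits}
Suppose that $\partial W$ has finitely many simple closed orbits. Every closed orbit $y$ then has a local Floer homology $\HF(y)$, which vanishes in degrees above $\hat\mu(y)+m$.

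\begin{Definition}
A simple closed orbit $x$ is \textbf{extremal} if
\[
\sup\{\,j-\hat\mu(x^k) : k\in\N,\ \HF_j(x^k)\neq0\,\}=m .
\]
\end{Definition}

The next theorem is the heart of the paper. It makes no assumption about fast orbits.

\begin{Theorem}\label{extremal}
If the boundary of a star-shaped domain has finitely many simple closed orbits, then every extremal orbit is irrationally elliptic.
\end{Theorem}

When the supremum is attained, some iterate of $x$ is a symplectically degenerate maximum. The harder case is that of an orbit which is such a maximum in some directions and an irrational rotation in the others. Homologically, a flow with such orbits can imitate an ellipsoid with some infinite axes, which has fewer than $n$ simple orbits. Something has to exclude this.

The classical argument for degenerate maxima looks for new orbits of long period in the degenerate directions. Along those directions the rotation in the elliptic directions varies. After many iterations the index of the expected orbits is therefore unknown, and comparison with a split model fails to detect them. We proceed differently. A normal form provides an approximate $\Z_p$-symmetry which fixes exactly the degenerate directions. Finiteness of the set of orbits makes a long sequence of continuation maps vanish in narrow action windows. A form of Smith theory passes this vanishing to the fixed set, where it is visibly false.

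\subsection{Related works}
For nondegenerate flows, Conjecture \ref{conj} was proved by Long and Zhu \cite{lz} in the convex case and by Gutt and Kang \cite{gk} under a weak form of dynamical convexity. Fan and Zhao \cite{fz} require only that all mean indices be at least one. Further consequences of finiteness for dynamically convex flows are obtained in \cite{cgg2}.

The combination of a bound on bar lengths, the Smith inequality and index recurrence used in Section \ref{proofmain} comes from \cite{cgg1}, which builds on Shelukhin's work \cite{sh}. We replace its use of dynamical convexity by a dimension count and Theorem \ref{extremal}.

Symplectically degenerate maxima were introduced by Hingston \cite{hi} and Ginzburg \cite{gi} in their work on the Conley conjecture. The case of Theorem \ref{extremal} in which the simple orbit is itself such a maximum is due to Ginzburg, Hein, Hryniewicz and Macarini \cite{ghhm}. The homogeneous functionals of Section \ref{tools} are in the spirit of Givental \cite{giv}. Lemma \ref{local} is a version of the Mayer--Vietoris property of Varolgunes \cite{va}, and Lemma \ref{nf} is a variant of the classical interpolation of a map by a flow.

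\section{Floer homology and sublevel sets}\label{tools}

We use coordinates $z=(z_0,\dots,z_m)$ on $\C^n$ and set $I_j=\pi|z_j|^2$. The flow of $\J\nabla A$, where $\J$ is multiplication by $i$, is denoted by $\varphi^t_A$. The \textbf{generating function} of a symplectic germ $\psi$ at $0$ which is $C^1$-close to the identity is the function $S$ with $S(0)=0$ and
\[
\psi(z)-z=\J\nabla S\big((z+\psi(z))/2\big).
\]

\subsection{Symplectic homology}
Assume that $\partial W$ has finitely many simple closed orbits. We grade $\SH^t=\SH^t(W)$ so that the initial class has degree $n$, and write $\SH(y)$ for the local symplectic homology of a closed orbit $y$. We use the following known facts. A general reference is \cite[Sect.~2]{cgg1}.

\begin{enumerate}
\item[(S1)] $\SH^t$ changes only when $t$ crosses a period. At a period there is an exact triangle $\SH^{t-}\to\SH^{t+}\to\bigoplus\SH(y)\to\SH^{t-}$, where the sum is over the orbits of period $t$ and the last map has degree $-1$. The same holds over $\Q$, and $\SH(y;\Q)$ is the tensor product of a graded space with $\Ho_*(S^1;\Q)$ \cite{gg2}.
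\item[(S2)] Every bar of $\SH^t$ has length at most $c(W)$. Indeed, the map $\SH^t\to\SH^{t+s}$ is multiplication by the image of the initial class in $\SH^s$ \cite{gs}.
\item[(S3)] $\dim\SH^{2t}\geq\dim\SH^t$ when $2t$ is not a period \cite{se,cgg1}.
\item[(S4)] $\HF(y)$ is supported in $[\mu_-(y),\mu_+(y)]\subset[\hat\mu(y)-m,\hat\mu(y)+m]$. Moreover $\dim\SH_j(y)\le\dim\HF_j(y)+\dim\HF_{j-1}(y)$, with equality if $y$ is simple or nondegenerate \cite{mc,fe}.
\item[(S5)] If no multiplier of $y$ other than $1$ is a $k$th root of unity, then $\HF(y^k)$ is $\HF(y)$ shifted up by $\mu_+(y^k)-\mu_+(y)$ \cite{gg1}. In particular $\dim\HF(y)$ is bounded over all closed orbits.
\item[(S6)] Suppose that the linearized return map of $y$ is sufficiently close to the identity in some symplectic coordinates, and let $d$ be the integer nearest to $\hat\mu(y)$. Then $\HF_{d+m}(y)\ne0$ if and only if the generating function of the return map has a strict local minimum at $0$ \cite{gi,gg1}.
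\end{enumerate}

\subsection{Finite-dimensional reduction}
A \textbf{homogeneous Hamiltonian} is a function on $\C^n$ which is smooth away from $0$ and positively homogeneous of degree two. It need not be positive. A star-shaped domain is a set $\{H\le1\}$ with $H$ positive and homogeneous, and $\varphi_H^t$ restricts to the Reeb flow on its boundary.

For homogeneous $A$ consider, on loops $z(t)=\sum\hat z_ke^{2\pi ikt}$, the functional
\[
\mathcal A_A(z)=\pi\sum_k k|\hat z_k|^2-\int_0^1A(z(t))\,dt .
\]
Let $V$ be spanned by finitely many Fourier modes of the coordinates, including all those with $2\pi|k|\le\sup\|A''\|+1$. Then $\mathcal A_A$ is strictly convex in the remaining positive modes and strictly concave in the remaining negative ones. So over each $v\in V$ there is a unique saddle loop $z(v)$ \cite{az}. It depends continuously on $v$, in the uniform norm. The function $\Phi_A(v)=\mathcal A_A(z(v))$ is $C^{1,1}$ and homogeneous, and $v$ is a critical point of it exactly when $z(v)$ is a $1$-periodic orbit of $A$. Set
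\[
\X(A)=\{v\in V: |v|=1,\ \Phi_A(v)<0\}.
\]
We always take $V$ large enough for the Hamiltonians at hand. Homology of these sets has coefficients in $\F_p$, for a prime $p$ chosen later. The following standard properties come directly from the construction.

\begin{enumerate}
\item[(R1)] If $A\le A'$ then $\X(A)\subset\X(A')$.
\item[(R2)] Adding a positive mode to $V$ preserves the homotopy type of $\X(A)$, and adding a negative mode replaces it by its join with a circle. This is compatible with inclusions in any finite family. So reduced and relative homology groups, and the maps between them, are independent of $V$ up to a shift in degree.
\item[(R3)] If no Hamiltonian in a smooth path $A_\tau$ has a nonzero $1$-periodic orbit, then the sets $\X(A_\tau)$ form a fibration over the interval. If the path is also monotone, the inclusions are homotopy equivalences.
\item[(R4)] Let $H_0$ be an integer combination of the $I_j$ and let $s\in\Z$. The substitution $z(t)\mapsto\varphi_{H_0}^{st}z(t)$ shifts the Fourier modes. It identifies $\X(A)$ with $\X(sH_0+A)$, simultaneously for all $H_0$-invariant $A$.
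\item[(R5)] If $A$ is invariant under a group of diagonal unitary maps with fixed subspace $E$, then the group acts on $\X(A)$ with fixed set $\X(A|_E)$.
\end{enumerate}

For small $\varepsilon>0$ the set $\X(\varepsilon|z|^2)$ is homotopy equivalent to a sphere of positive dimension. For $A>0$, we denote the image of its fundamental class by $e\in\Ho_*(\X(A))$.

\subsection{Locality}
The effect of a perturbation supported in an invariant region does not depend on the flow elsewhere.

\begin{Lemma}\label{local}
Let $A\le A'$ and $f_1\le f_2$ be homogeneous Hamiltonians. Let $\mathcal C\subset\C^n\setminus0$ be an open cone on which $A=A'$, which contains the supports of $f_1$ and $f_2$ away from $0$, and which is invariant under the flows of $A+f_1$ and $A+f_2$. Then inclusion induces an isomorphism
\[
\Ho_*\big(\X(A+f_2),\X(A+f_1)\big)\to\Ho_*\big(\X(A'+f_2),\X(A'+f_1)\big).
\]
\end{Lemma}

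\begin{proof}
Let $A^\tau$, $\tau\in\R$, be a smooth path of convex combinations of $A$ and $A'$, equal to $A$ for $\tau\le0$ and to $A'$ for $\tau\geq1$. On the product of the unit sphere of $V$ with $\R$, consider the four functions $\Phi_{A+f_i}(v)$ and $\Phi_{A^\tau+f_i}(v)$. The open sets on which they are negative form a square of inclusions. Let $\mathcal K$ be the total complex of the constant sheaves on these sets, extended by zero.

We claim that the microsupport of $\mathcal K$ contains no nonzero multiple of $d\tau$. Fix $(v,\tau)$, and call one of the four functions singular if $v$ is a critical point of it in $V$. For a nonsingular function, the microsupport of its sheaf over $(v,\tau)$ is either zero or contained in the line spanned by its differential, which is then not the line of $d\tau$ \cite[Sect.~5.3]{ks}.

For a singular function, $z(v)$ is a periodic orbit, so it either lies in $\mathcal C$ or misses $\mathcal C$. In the first case, exchanging $A$ with $A^\tau$ changes neither the saddle loop nor the function near $(v,\tau)$. In the second case the same is true of exchanging $f_1$ with $f_2$. The two cases cannot occur together, because a row and a column of the square share a vertex. Thus the singular functions cancel from $\mathcal K$ in pairs near $(v,\tau)$, and the claim follows.

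By \cite[Sect.~5.4]{ks}, the direct image of $\mathcal K$ on $\R$ is constant. It vanishes at $\tau=0$, hence at $\tau=1$. Its stalk there is the total complex of the compactly supported cochains of the four sets in the statement. Poincar\'e duality finishes the proof.
\end{proof}

\subsection{Passing to fixed sets}
A map that vanishes in homology need not vanish on the fixed sets of a group action. A long enough composition of such maps does. It is important that the length required below is a sum, and not a product.

\begin{Lemma}\label{smith}
Let $\Z_p$ act smoothly on a manifold of dimension at most $d$. Let $U_i^j$, for $0\le i\le k_1$ and $0\le j\le k_2$, be invariant open sets, increasing in both indices, with fixed sets $F_i^j$. Suppose that all the maps
\[
\Ho_*(U_i^{j-1},U_{i-1}^{j-1})\to\Ho_*(U_i^{j},U_{i-1}^{j})
\]
vanish. If $k_2\geq k_1+d+2$, then $\Ho_*(F_{k_1}^0,F_0^0)\to\Ho_*(F_{k_1}^{k_2},F_0^{k_2})$ vanishes.
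\end{Lemma}

\begin{proof}
Let $P_*$ be the standard resolution of $\F_p$, with one free $\F_p[\Z_p]$-generator in each degree, truncated above degree $d+2$. Put $C^j=C_*(U_{k_1}^j,U_0^j)\otimes_{\Z_p}P_*$, and filter it by the subcomplexes
\[
\sum_{i+k\le l}C_*(U_i^j,U_0^j)\otimes_{\Z_p}P_k,\qquad 1\le l\le k_1+d+2 .
\]
Each graded piece is a direct sum of shifts of complexes $C_*(U_i^j,U_{i-1}^j)$. Hence $C^{j-1}\to C^j$ lowers the filtration level of every homology class, and $C^0\to C^{k_2}$ vanishes in homology.

In degree $d+1$ the homology of $C^j$ is the Borel homology of $(U^j_{k_1},U^j_0)$. The Borel homology of a pair $(U_i^j,F_i^j)$ vanishes above degree $d$, since the action is free off the fixed set. So the Borel homology of $(F^j_{k_1},F^j_0)$ in degree $d+1$ injects into that of $C^j$. This group is naturally the direct sum of all the ordinary homology groups of $(F^j_{k_1},F^j_0)$.
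\end{proof}

\section{A normal form near an extremal orbit}

In this section $\partial W$ has finitely many simple closed orbits and $x$ is an extremal orbit. Its return map is a symplectic germ $\phi$ at $0\in\C^m$. Let $2\ell$ be the number of its multipliers that are not roots of unity.

\subsection{The linear part}

\begin{Lemma}\label{linear}
There is a prime $p$ with the following property. For every $\epsilon>0$ there are $q\in p\N$, integers $\nu_1,\dots,\nu_m$, symplectic coordinates, and a quadratic form $S_0$ with $\|S_0''\|<\epsilon$, such that:
\begin{enumerate}
\item $D\phi(0)=\rho\circ\varphi_{S_0}^{1/q}$, where $\rho=\operatorname{diag}(e^{2\pi i\nu_j/q})$ preserves $S_0$;
\item $p\mid\nu_j$ if and only if $j>\ell$;
\item $S_0=\sum_{j\le\ell}\eta_jI_j+S_1(z_{\ell+1},\dots,z_m)$, with $\eta_j>0$ and $\J S_1''$ nilpotent;
\item the generating function of $\phi^q$ has a strict local minimum at $0$.
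\end{enumerate}
In particular, $x$ is irrationally elliptic if $\ell=m$.
\end{Lemma}

\begin{proof}
For any closed orbit, $\mu_+-\hat\mu\le\sum(1-2\theta)$. Here the sum runs over the multipliers $e^{2\pi i\theta}$, $0\le\theta<1$, of the first Krein kind, and $\pm1$ are counted with half their multiplicities. So along a sequence of iterates $x^k$ realizing the supremum, all multipliers lie on the unit circle and tend to $1$. Eventually $k$ is divisible by the least common multiple $k_0$ of the orders of the roots of unity among the multipliers of $x$.

For such $k$, the map $D\phi^k(0)$ is close to the identity in suitable coordinates. By (S6) the generating function of $\phi^k$ has a minimum. Its Hessian is invariant under $D\phi(0)$, and is positive definite on the subspace belonging to the multipliers that are not roots of unity. On this subspace, therefore, $D\phi(0)=\operatorname{diag}(e^{2\pi i\theta_j})_{j\le\ell}$ in suitable coordinates, and the $k\theta_j$ are small and positive modulo $1$.

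It follows that the closure of $k_0\N\theta$ in $\R^\ell/\Z^\ell$ contains a circle $\R w$ with $w\in\N^\ell$, if $\ell>0$. Fix a prime $p$ larger than all the $w_j$. For small $\epsilon'>0$ choose $q'\in k_0\N$ with $q'\theta$ very close to $(1/p+\epsilon')w$, and put $q=pq'$. Then $q\theta_j=\nu_j+\eta_j$, with $\nu_j\equiv w_j \pmod p$ and $\eta_j$ small and positive.

On the complementary subspace, the semisimple part of $D\phi(0)$ has order dividing $q'$. We write it as $\operatorname{diag}(e^{2\pi i\nu_j/q})_{j>\ell}$, with $p\mid\nu_j$. Its centralizer is reductive, so the logarithm of the unipotent part can be made arbitrarily small by conjugation within the centralizer. This gives (1)--(3).

Finally, $\mu_+(x^q)$ and $\mu_+(x^k)$ exceed the integers nearest to the respective mean indices by the same amount. By (S5), applied to $x^{k_0}$, the homology $\HF(x^q)$ is nonzero in the top degree. Now (4) follows from (S6).
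\end{proof}

\subsection{Interpolation and symmetry}
The minimum in Lemma \ref{linear} may be flat, so a normal form with an error that is flat at $0$ would be of no use. We need an error which is small compared with the function itself.

\begin{Lemma}\label{nf}
Let $N\in\N$, and let $\epsilon$ in Lemma \ref{linear} be sufficiently small in terms of $N$ and $m$. After a symplectic change of coordinates tangent to the identity,
\[
\phi=\rho\circ\varphi_h^{1/q}\circ\psi .
\]
Here $h$ is $\rho$-invariant, positive away from $0$, and has quadratic part $S_0$, and the generating function of $\psi$ is $O(h^N)$.
\end{Lemma}

\begin{proof}
Let $S$ be the generating function of $\phi^q$. Let $\Oo^d$ be the space of smooth germs which are $O(S^{d/2})$, and let $B_w$ be the ball of radius $\sqrt{S(w)}$ about $w$. Since $S\geq0$ and $\|S''\|\le2\epsilon$ near $0$, we have $|\nabla S|^2\le4\epsilon S$. So $S$ is comparable to $S(w)$ on $B_w$. We need three facts.

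\emph{(a) Derivatives of elements of $\Oo^d$ lie in $\Oo^{d-1}$.} This follows from Taylor's formula on $B_w$ and the equivalence of norms on polynomials of bounded degree.

\emph{(b) If $u(0)=0$ and $du\in\Oo^d$, then $u\in\Oo^{d+1-2m}$.} The critical point $0$ of $S$ is isolated, so the small sublevel sets of $S$ are connected. The set $\{S\le S(w)\}$ is covered by $O(S(w)^{-m})$ balls of radius $\sqrt{S(w)}$ with centers in it. Hence $w$ is joined to $0$ by a path of length $O(S(w)^{1/2-m})$ on which $S=O(S(w))$.

\emph{(c) $S\circ\phi^{\pm1}\le2S$ near $0$.} The function $\sigma(z)=S((z+\phi^qz)/2)$ is, up to sign, the symplectic area swept out by the chord $[z,\phi^qz]$ as $z$ moves away from $0$. As $\phi$ preserves areas and commutes with $\phi^q$, the difference $\sigma\circ\phi-\sigma$ is the area between a chord and the image of a chord. This is $O(|\phi^qz-z|^3)=O(S^{3/2})$. Also $\sigma/S=1+O(\epsilon)$.

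\medskip
\noindent\textbf{Step 1. Averaging operators.} Let $\Gamma_s$ be a smooth compact family of germs with $|\Gamma_s-\id|=O(\sqrt{\epsilon S})$ and $\|D\Gamma_s-\id\|=O(\epsilon)$. Put $\Mm u=\int u\circ\Gamma_s\,ds$, for a probability measure $ds$. We claim that $\Mm$ induces a bijection of $\Oo^d/\Oo^{d+1}$ when $\epsilon$ is small in terms of $d$ and $m$.

Let $T_w$ take the Taylor polynomial of degree $d$ at $w$. Let $\Mm_w$ be the operator on polynomials of degree at most $d$ defined by the affine approximations of the $\Gamma_s$ at $w$. In the supremum norm on $B_w$, it is close to the identity. For $u\in\Oo^d$,
\[
\Mm u=\Mm_wT_wu+O\big(S(w)^{(d+1)/2}\big)\quad\text{on }B_w ,
\]
which gives injectivity. Next put $g(w)=(\Mm_w^{-1}T_wu)(w)$. This is a smooth germ in $\Oo^d$. Moving the base point within $B_w$ changes $\Mm_w$ by $O(\sqrt{S(w)})$ and $T_wu$ by $O(S(w)^{(d+1)/2})$. So $g=\Mm_w^{-1}T_wu+O(S(w)^{(d+1)/2})$ on $B_w$. Evaluating $\Mm g$ at $w$ gives $\Mm g-u\in\Oo^{d+1}$.

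\medskip
\noindent\textbf{Step 2. Interpolation.} Write $S_h$ for the generating function of $\varphi_h^1$. Let $\Gamma_{\tau,t}(w)$ be the point at time $t$ on the trajectory of $h+\tau g$, of duration one, whose endpoints have midpoint $w$. The first variation of the action gives
\begin{equation}\label{var}
S_{h+g}-S_h=\int_0^1\!\!\int_0^1 g\circ\Gamma_{\tau,t}\,dt\,d\tau .
\end{equation}
The germs $h$ used below satisfy $0\le h\le4S$ and $\|h''\|=O(\epsilon)$, so Step 1 applies to their trajectories.

A polynomial $Q$ of degree two with small Hessian generates the time-one map of $Q+\frac12\langle P(Q'')\nabla Q,\nabla Q\rangle$. Here $P$ is the analytic matrix function defined by $\J(B+BP(B)B)=2\operatorname{artanh}(\J B/2)$. Put
\[
h=S+\tfrac12\langle P(S'')\nabla S,\nabla S\rangle .
\]
On $B_w$ this differs by $O(S(w)^{3/2})$ from the polynomial associated with the quadratic Taylor polynomial of $S$ at $w$. By \eqref{var}, $S-S_h\in\Oo^3$.

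Suppose that $S-S_h\in\Oo^d$ with $d\geq3$. For $g\in\Oo^d$, replacing $\Gamma_{\tau,t}$ by $\Gamma_{0,t}$ in \eqref{var} causes an error in $\Oo^{2d-2}\subset\Oo^{d+1}$. By Step 1 we can therefore choose $g$ with $S-S_{h+g}\in\Oo^{d+1}$. Repeating this, we arrange that $S-S_h\in\Oo^d$ for any prescribed $d$. The function $h$ is comparable to $S$ and has quadratic part $S_0$.

\medskip
\noindent\textbf{Step 3. Symmetry.} Write $\equiv$ for equality modulo $\Oo^{d'}$. Each of the finitely many operations below lowers $d'$ by an amount depending only on $m$.

We have $\varphi_h^1\equiv\phi^q$. By (c), also $\varphi^1_{h\circ\phi}=\phi^{-1}\varphi_h^1\phi\equiv\phi^q$. So $S_{h\circ\phi}\equiv S_h$ by (b). The function $h\circ\phi$ has quadratic part $S_0$ as well. Applying \eqref{var} with $g=h\circ\phi-h$, and the injectivity in Step 1 degree by degree, we get $h\circ\phi\equiv h$.

The symplectic germ $R=\phi\circ\varphi_h^{-1/q}$ therefore satisfies $R^q\equiv\id$ and $h\circ R\equiv h$, and $DR(0)=\rho$. In the coordinates $\frac1q\sum_{j=0}^{q-1}\rho^{-j}R^j$ we have $R\equiv\rho$. Let $\lambda$ be a primitive of the symplectic form in these coordinates, and let $\bar\lambda$ be its average under $\rho$. Since $R^*\lambda-\lambda$ is exact, $\bar\lambda-\lambda$ is the sum of an exact form and a form $\equiv0$. Moser's method gives a diffeomorphism $\equiv\id$ taking $d\lambda$ to $d\bar\lambda$. The equivariant Darboux theorem then makes $d\bar\lambda$ standard.

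We still have $R\equiv\rho$. Replace $h$ by its average under $\rho$, which is $\equiv h$. Then $\psi=\varphi_h^{-1/q}\rho^{-1}\phi\equiv\id$, and its generating function is $\equiv0$ by (b). If $d$ was large enough, this function is $O(h^N)$.
\end{proof}

\subsection{A global model}
Let $W=\{H\le1\}$, let $L\subset\C^n$ be the $z_0$-axis, and put $I'=I_1+\dots+I_m$.

\begin{Proposition}\label{model}
Let $N\in\N$ and $\epsilon>0$. After rescaling $H$ and composing it with a homogeneous symplectomorphism of $\C^n\setminus0$, there are homogeneous Hamiltonians $H_0=qI_0+\sum\nu_jI_j$ and $G$ such that:
\begin{enumerate}
\item the subgroup $\Z_p$ of the circle action of $H_0$ has fixed subspace $E=\{z_1=\dots=z_\ell=0\}$;
\item $G$ is $H_0$-invariant and nonnegative, it vanishes exactly on $L$, and $\|G''\|\le\epsilon$;
\item along $L\setminus0$ the matrix $\J(G|_E)''$ is nilpotent and of constant rank;
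\item $H=H_0+G+O(G^N)$ on the unit sphere near $L$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Apply Lemmas \ref{linear} and \ref{nf} with a much smaller $\epsilon$, and rescale so that $x$ has period $1/q$. Near $L$ write $z_0=\sqrt{I_0/\pi}\,e^{2\pi i\vartheta}$ and $\zeta_j=e^{-2\pi i\nu_j\vartheta/q}z_j$. Since $h$ is $\rho$-invariant, the hypersurface
\[
\{H_0+h(\zeta)=1\}
\]
is well defined near $L$. It is $H_0$-invariant, and is the unit level of a homogeneous function $H_0+G$. On it $G=h(\zeta)$. It meets $L$ in a closed orbit of period $1/q$ with return map $\rho\circ\varphi_h^{1/q}$.

Along $L$ the Hessian of $G$ is $S_0''$, rotated by the circle action. Interpolate, in a thin cone about $L$, between $G$ and a multiple of $I'$ whose Hessian is of the size of $S_0''$. This gives a global $G$ satisfying (2) and (3). Property (1) is Lemma \ref{linear}(2).

Scaling the generating function of $\psi$ shows that $\psi$ is generated by a time-dependent Hamiltonian which is $O(h^N)$ and vanishes near the ends of the time interval. So we can add a $\vartheta$-dependent term of size $O(h^N)$ to $h(\zeta)$ and obtain a hypersurface whose orbit has period $1/q$ and return map $\phi$. The period and the return map determine the germ of a contact form along a simple orbit. Hence this germ is strictly contactomorphic to the germ of $\partial W$ along $x$.

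It remains to extend this contactomorphism to the sphere. Adding $q$ to $\nu_1$ changes the mean index of the model orbit by two and affects nothing above. So we may assume that the two mean indices agree, which means that the germ respects the framings coming from the sphere. Since $n\geq3$, any two positively transverse knots in $S^{2n-1}$ are transversely isotopic, by the $h$-principle \cite{em} and general position. The contact neighborhood and isotopy extension theorems \cite{ge} now provide the extension. Its homogeneous lift gives (4).
\end{proof}

\section{The Proof of Theorem \ref{extremal}}

Suppose that $\partial W$ has finitely many simple closed orbits and that $x$ is extremal. By Lemma \ref{linear} it suffices to show that $\ell=m$. Assume instead that $\ell<m$, so that $E\neq L$.

\medskip
\noindent\textbf{Step 1. The constants.} Let $N$ be large and $\epsilon$ small, both depending only on $n$. They are specified in Steps 4 and 3, respectively. Apply Proposition \ref{model}, and put $H_*=H_0+G$. Fix a positive, $H_0$-invariant, homogeneous Hamiltonian $H_+$ equal to $H_*$ near $L$.

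For $\alpha>0$, call an integer $s$ \emph{good} if no period of $H$ lies in $(s,s+3\alpha]$. A simple orbit of rational period spoils no integers when $\alpha$ is small. One of irrational period $T$ spoils a set of density at most $3\alpha/T$, by equidistribution. So we can fix $\alpha<1/20$ for which the good integers have density greater than $1/2$.

Finally let $K$ be a large integer, and put
\[
b=K^{-1},\qquad\delta=K^{2-N}.
\]

\medskip
\noindent\textbf{Step 2. Vanishing in narrow windows.} For homogeneous Hamiltonians $A$ and $P>0$, define
\[
M_P(A,a)=\Ho_*\big(\X(A+(a+b)P),\X(A+aP)\big).
\]
The map $M_P(A,a)\to M_P(A,a+b)$ is always zero.

\begin{Lemma}\label{vanish}
If $s\in(K,2K)$ is good and $\delta\le a\le2\alpha$, then the map
\[
M_{H_+}((s-1)G,a)\to M_{H_+}((s+1)G,a+\delta)
\]
vanishes.
\end{Lemma}

\begin{proof}
The cones $\mathcal C_t=\{G<tbH_+\}$ shrink to $L$ as $K$ grows. Let $H'$ be an interpolation between $H_*$ on $\mathcal C_4$ and $H$ outside $\mathcal C_5$. By Proposition \ref{model}(4),
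\[
(t-\delta/2)H\le tH'\le(t+\delta/2)H\qquad\text{for }0\le t\le3K .
\]
So the map $M_{H'}(sH',a)\to M_{H'}(sH',a+\delta)$ factors through $M_H(sH,a+\delta/2)$. This group is zero by (R3), because $s$ is good.

Choose a smooth function $\chi$ with $0\le\chi\le1$, $\chi(t)\geq1-t$ for $t\geq0$, and $\chi(t)=0$ for $t\geq2$. Put $f=bH_+\,\chi(G/(bH_+))$. Then $f$ is $H_0$-invariant, is supported in $\mathcal C_3$, and satisfies
\begin{equation}\label{f}
bH_+-G\le f\le bH_+ .
\end{equation}
Consider the following property of a pair $(A,P)$.

\smallskip
\begin{itemize}
\item[$(*)$] If a class in $M_P(A,a)$ vanishes in $M_P(A+f,a)$, then its image in $M_P(A,a+\delta)$ comes from $M_P(A-f,a+\delta)$.
\end{itemize}
\smallskip

We have just seen that $(sH',H')$ has this property. Let $Z^+$ and $Z^-$ be the homologies of the mapping cones of the chain maps inducing
\[
M_P(A,a)\to M_P(A+f,a)\quad\text{and}\quad M_P(A-f,a+\delta)\to M_P(A,a+\delta).
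\]
Property $(*)$ says that the composition $Z^+\to M_P(A,a)\to M_P(A,a+\delta)\to Z^-$ is zero.

Choose $\hat H\geq\max(H',H_*,H_+)$ equal to $H_*$ on $\mathcal C_3$. On $\mathcal C_3$, all the Hamiltonians involved are functions of the commuting pair $G$, $H_*$, so their flows preserve $\mathcal C_3$. By Lemma \ref{local} and the five lemma, the inclusions identify the groups $Z^\pm$ for each of the pairs $(sH',H')$ and $(sH_*,H_+)$ with those for $(s\hat H,\hat H)$. These identifications commute with the composition above. Hence $(sH_*,H_+)$ has property $(*)$. By (R4), so does $(sG,H_+)$.

We now drop the subscript $H_+$. By \eqref{f},
\[
(s-1)G\le sG+f-bH_+\le sG\le sG-f+bH_+\le(s+1)G .
\]
Let $\xi\in M(sG,a)$ come from $M((s-1)G,a)$. Then it comes from $M(sG+f,a-b)$, so it vanishes in $M(sG+f,a)$. By $(*)$, its image in $M(sG,a+\delta)$ comes from $M(sG-f,a+\delta)$. The map from this group to $M((s+1)G,a+\delta)$ factors through $M(sG-f,a+\delta+b)$, and so is zero.
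\end{proof}

\noindent\textbf{Step 3. Restriction to the degenerate directions.} Choose good integers $s_1<\dots<s_{k_2}$ in $(K,2K)$, at least two apart, with $k_2\geq K/5$. Put $s_0=K-1$ and $k_1=\lceil\alpha K\rceil$, and define
\[
U_i^j=\X\big((s_j+1)G+(ib+(j+1)\delta)H_+\big),\qquad 0\le i\le k_1,\quad 0\le j\le k_2 .
\]
By Lemma \ref{vanish}, all the maps $\Ho_*(U_i^{j-1},U_{i-1}^{j-1})\to\Ho_*(U_i^j,U_{i-1}^j)$ vanish.

These Hamiltonians have Hessians bounded by $2\epsilon K+O(1)$. By (R2) we may therefore use a space $V$ with $\dim V\le2n\epsilon K+O(1)$. Take $\epsilon=1/(40n)$. Then $k_2\geq k_1+\dim V+2$ for large $K$, and Lemma \ref{smith} applies to the action of $\Z_p$.

From now on all Hamiltonians are restricted to $E$. By (R5), the conclusion of Lemma \ref{smith} is that
\begin{equation}\label{zero}
\Ho_*(F_{k_1}^0,F_0^0)\to\Ho_*(F_{k_1}^{k_2},F_0^{k_2})\quad\text{vanishes,}
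\end{equation}
where
\[
F_{k_1}^0\supset\X(KG+\alpha H_+)\quad\text{and}\quad F_0^{k_2}\subset\X(2KG+K^{3-N}H_+).
\]

Since $G$ is positive off $L$, we have $KG+\alpha H_+\geq\varepsilon I_0+\frac32I'$ for some small $\varepsilon>0$ and all large $K$. The set $\X(\varepsilon I_0+\frac32I')$ is a homotopy sphere whose dimension exceeds the degree of $e$ by $2(m-\ell)>0$. Hence $e\in\Ho_*(F_0^0)$ vanishes in $F_{k_1}^0$, and is the boundary of a relative class. By \eqref{zero},
\begin{equation}\label{dead}
e=0\quad\text{in}\quad\Ho_*\big(\X(2KG+K^{3-N}H_+)\big).
\end{equation}

\medskip
\noindent\textbf{Step 4. The class $e$ survives.} We now contradict \eqref{dead}, using the degeneracy of $G$ on $E$.

Let $B\geq0$ be the normal Hessian of $G$ at a point of $L\setminus0$. The skew-symmetric matrix $B^{1/2}\J B^{1/2}$ has the same spectrum as the nilpotent matrix $\J B$, so it is zero. Thus the images of the matrices $B$ form an isotropic subbundle $\mathcal L$ of the normal bundle of $L$.

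Choose a homogeneous Hamiltonian $Y$, vanishing to second order on $L$, whose linearized flow is $e^{-\tau}$ on $\mathcal L$, is $e^{\tau}$ on $\J\mathcal L$, and is the identity on their orthogonal complement. By cutting it off in a thin cone, we may bound $\|Y''\|$ in terms of $n$ alone. Let $\Psi=\varphi_Y^{\log K}$. The Hessian of $2KG\circ\Psi$ along $L$ is $O(K^{-1})$. By Gronwall's inequality, $2KG\circ\Psi$ and $H_+\circ\Psi$ have $C^3$-norms near the unit sphere that grow at most like a power of $K$, with exponent depending only on $n$. So there is $C=C(n)$ such that, for large $K$ and $\kappa=K^{-2C-2}$,
\[
H_+\circ\Psi\le K^C(I_0+I'),\qquad 2KG\circ\Psi\le K^CI',
\]
and $2KG\circ\Psi\le\frac12I'$ where $I'\le3\kappa I_0$.

Choose $\Lambda\in\frac12+\Z$ with $3K^C\le\Lambda\le3K^C+1$. Let $g$ be a smooth convex function which equals $t/2$ for $t\le\kappa$ and has slope $\Lambda$ for $t\geq2\kappa$. Then $g(t)\geq K^Ct$ for $t\geq3\kappa$. Put
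\[
\Gamma_a=I_0\,g(I'/I_0)+a(I_0+I'),\qquad |a|\le a_0=\kappa/10 .
\]
We take $N\geq3C+6$, which gives
\begin{equation}\label{upper}
2KG+K^{3-N}H_+\le\Gamma_{a_0}\circ\Psi^{-1}.
\end{equation}

With $t=I'/I_0$, the flow of $\Gamma_a$ rotates $z_0$ with frequency $g(t)-tg'(t)+a$ and the other coordinates with frequency $g'(t)+a$. It has no nonzero $1$-periodic orbit in $\{z_0=0\}$, since $\Lambda+a\notin\Z$. On a $1$-periodic orbit with $0<t<\infty$ we would have $g'(t)\geq0.9$, and hence
\[
0.4\kappa\le tg'(t)-g(t)\le2\kappa\Lambda<1/4 .
\]
The frequency of $z_0$ would then not be an integer. So the only nonzero $1$-periodic orbits are the constant loops in $L$, and they occur at $a=0$.

The same is true of the quadratic Hamiltonians $\Gamma_a^0=\frac12I'+a(I_0+I')\le\Gamma_a$, which agree with $\Gamma_a$ near $L$. For either family, the sets $\X(\cdot)$ are the sublevel sets of the function $a(v)$ defined implicitly by $\Phi=0$. These two functions have the same critical circle, at level zero, and agree near it. By deformation and excision,
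\[
\Ho_*\big(\X(\Gamma^0_{a_0}),\X(\Gamma^0_{-a_0})\big)\to\Ho_*\big(\X(\Gamma_{a_0}),\X(\Gamma_{-a_0})\big)
\]
is an isomorphism. On the left is a pair of homotopy spheres whose dimensions differ by two, and $e$ is the fundamental class of the larger one. So $e$ is nonzero in both relative groups, and in particular in $\Ho_*(\X(\Gamma_{a_0}))$.

The Hamiltonians $\Gamma_{a_0}\circ\varphi_Y^{-\tau}$ are positive and have no nonzero $1$-periodic orbits. By (R3), $e\neq0$ in $\Ho_*(\X(\Gamma_{a_0}\circ\Psi^{-1}))$. Together with \eqref{upper}, this contradicts \eqref{dead}. The proof of Theorem \ref{extremal} is complete. \qed

\section{The Proof of Theorem \ref{main}}\label{proofmain}

We may assume that there are finitely many simple closed orbits $x_1,\dots,x_r$. By hypothesis their periods $T_i$ are at least $c=c(W)$. We must show that $r\geq n$, and that some $x_i$ is irrationally elliptic.

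Let $k_0$ be an even integer divisible by the orders of all roots of unity among the multipliers of the $x_i$. An \textbf{$\epsilon$-recurrence} is a number $D>0$ together with $k_1,\dots,k_r\in k_0\N$ such that
\[
|k_iT_i-D|<\epsilon\quad\text{and}\quad|\lambda^{k_i}-1|<\epsilon
\]
for all $i$ and all multipliers $\lambda$ of $x_i$ on the unit circle. For each $\epsilon$ these occur with bounded gaps, by almost periodicity. The number $\hat\mu(x_i^{k_i})$ is within $O(\epsilon)$ of an even integer $d_i$. As in the index recurrence theorem \cite{lz,gg2}, for fixed $l$ and small $\epsilon$,
\begin{equation}\label{rec}
\mu_+(x_i^{k_i+l})=d_i+\mu_+(x_i^l),\qquad\mu(x_i^{k_i-l})=d_i-\mu(x_i^l),
\end{equation}
where the second formula assumes that $x_i^l$ is nondegenerate. We take $\epsilon$ small compared with $c$ and with the nonzero differences $T_i-c$.

\medskip
\noindent\textbf{Step 1. The homology is one-dimensional.} By (S2), (S4) and (S5), the dimension of $\SH^t$ is bounded. Let $\beta$ be its maximum. By (S3), the dimension equals $\beta$ at all non-periods in arbitrarily long intervals. Choose an $\epsilon$-recurrence $D$ with $[D,D+2c]$ inside such an interval.

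The orbits with $T_i=c$ share the same $k_i=k$. Because there are no fast orbits, the only period in $(D+\epsilon,D+\epsilon+c]$ is $(k+1)c$. By (S2), all $\beta$ bars containing $D+\epsilon$ end there, and so $\beta$ new bars begin there. Using (S1), (S4) and (S5), and summing over those $i$ with $T_i=c$, we get
\begin{equation}\label{count}
2\beta=\sum\dim\SH(x_i^{k+1})\le2\sum\dim\HF(x_i)=\sum\dim\SH(x_i).
\end{equation}
At the action $c$, on the other hand, only one bar is present to be ended. The right-hand side of \eqref{count} is therefore $1+\dim\SH^{c+}\le1+\beta$. Hence $\beta=1$. By (S3), $\dim\SH^t=1$ for every non-period $t>0$.

Let $\deg(t)$ be the degree of $\SH^t$. By the universal coefficient theorem, the rational homology is also one-dimensional and lies in this degree. If $\deg$ jumps at $t$, then (S1) shows that the rational local homology at $t$ has one generator in degree $\deg(t-)+1$ and one in degree $\deg(t+)$. These degrees are consecutive, so the jump equals $+2$. Thus $\deg$ is nondecreasing and congruent to $n$ modulo $2$.

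\medskip
\noindent\textbf{Step 2. An extremal orbit.} Since $\beta=1$, equality holds in \eqref{count} for every $\epsilon$-recurrence. So exactly one orbit of period $c$, say $x_1$, has nonzero local homology. The group $\SH(x_1)$ lies in two consecutive degrees, one of which is $n+1$. By (S5) and \eqref{rec}, $\SH(x_1^{k_1+1})$ lies in the same degrees shifted by $d_1$. This orbit ends the bar containing $D+\epsilon$. Comparing parities, we find that
\begin{equation}\label{top}
\deg(D+\epsilon)=d_1+n
\end{equation}
for every $\epsilon$-recurrence.

Recurrences have bounded gaps and $\deg$ is monotone, so $\deg(t)=t\hat\mu(x_1)/c+O(1)$. By (S1) and (S4), any $x_i$ with a sufficiently high iterate $y$ satisfying $\SH(y)\neq0$ must have $\hat\mu(x_i)/T_i=\hat\mu(x_1)/c$. For such an orbit, $d_i=d_1$ at every $\epsilon$-recurrence with $\epsilon$ small.

The bar containing $D+\epsilon$ ends at $(k_1+1)c$ and has length at most $c$. So it begins at one of the orbits $x_i^{k_i}$, and $\SH_{d_1+n}(x_i^{k_i})\neq0$ by \eqref{top}. For large $D$ we have $d_i=d_1$, and then (S4) gives $\HF_{d_i+m}(x_i^{k_i})\ne0$. Let $\epsilon\to0$ and $D\to\infty$, and pass to a subsequence on which $i$ is constant. This shows that $x_i$ is extremal. By Theorem \ref{extremal} it is irrationally elliptic. In particular, all its iterates are nondegenerate.

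\medskip
\noindent\textbf{Step 3. The count.} Fix an $\epsilon$-recurrence $D$ from this subsequence, with $\epsilon$ small, so that $\mu(x_i^{k_i})=d_1+m$. Choose a second recurrence $D''\gg D$, with integers $k_j''$ and a far smaller error. Then $D'=D''-D$, with the integers $k_j'=k_j''-k_j$, is again an $\epsilon$-recurrence, and $d_1'=d_1''-d_1$. By \eqref{rec},
\[
\mu(x_i^{k_i'})=d_1'-m .
\]
The local homology of this orbit lies in degrees $d_1'-n+1$ and $d_1'-n+2$. By (S1) and parity, $\deg=d_1'-n$ just before its period. By \eqref{top}, $\deg(D'+\epsilon)=d_1'+n$.

So $\deg$ jumps at least $n$ times in $(D'-\epsilon,D'+\epsilon)$. Each simple orbit has exactly one iterate with period in this interval. Therefore $r\geq n$. \qed

\end{document}
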